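\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Wh}{\operatorname{Wh}}

\begin{document}
\title{Compactifications of five-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{manifold, end, inward tame, completion, Z-compactification, 4-dimensional surgery}

\begin{abstract}
Siebenmann's thesis characterizes the open manifolds of dimension at least six that are interiors of compact manifolds. Gu and Guilbault extended that characterization to manifolds with noncompact boundary. Both theorems hold in dimensions at most three and fail in dimension four. For topological completions, dimension five has remained open. We show that both theorems fail there. One counterexample is an open aspherical manifold, and another has interior $\R^5$. A third becomes standard after multiplication by an interval, so no condition that is insensitive to that operation can repair the theorem.

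Our second main theorem converts $4$-dimensional surgery problems into $5$-dimensional completion problems. The counterexamples come from applying it to the Poincar\'e complexes without manifold models recently constructed by OpenAI.
\end{abstract}
\maketitle

\section{Introduction}

Siebenmann \cite{Sie65} determined when a boundary can be added to an open $m$-manifold, provided $m\geq 6$. Following work of O'Brien \cite{Obr83}, Gu and Guilbault \cite{GG20} solved the corresponding problem for manifolds whose boundary is already present and noncompact. Their conditions remain sufficient for $m\leq 3$, and they are insufficient for $m=4$. For $m=5$ they are known to produce a topological completion when the relevant fundamental groups are ``good'' in the sense of Freedman and Quinn. Here we show that some restriction on the groups is needed. This decides the last dimension in which the validity of the theorem was unknown.

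\subsection{The Noncompletion Theorem}

A \emph{completion} of a manifold $M$ is a compact topological manifold $\widehat M$ together with a compactum $C\subseteq\partial\widehat M$ and a homeomorphism $\widehat M\setminus C\approx M$. The Manifold Completion Theorem of \cite{GG20} says that, for $m\geq6$, an $m$-manifold $M$ has a completion exactly when
\begin{enumerate}[(a)]
\item $M$ is inward tame,
\item $M$ is peripherally $\pi_1$-stable at infinity,
\item the finiteness obstruction $\sigma_\infty(M)$ vanishes, and
\item the torsion obstruction $\tau_\infty(M)$ vanishes.
\end{enumerate}
For open manifolds this is Siebenmann's theorem.

\begin{theorem}[Noncompletion Theorem]\label{main}
There are smooth $5$-manifolds $W$, $M$ and $U$, each satisfying Conditions (a)--(d) and having no completion, with the following properties.
\begin{enumerate}
\item $W$ is open and aspherical. It is an infinite cyclic cover of a closed manifold.
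\item The interior of $M$ is homeomorphic to $\R^5$.
\item $U\times[0,1]\approx U_0\times[0,1]$, where $U_0=\bigl(\natural_r\,S^1\times D^3\bigr)\times\R$ for some $r$.
\end{enumerate}
\end{theorem}

\begin{remark}
We add three observations.
\begin{enumerate}
\item By (1), Siebenmann's theorem is false for topological $5$-manifolds. Farrell's fibering theorem fails along with it; see Corollary \ref{fiber}.
\item The manifold $U_0$ is completable. It has the same infinite simple homotopy type as $U$, and the same stable peripheral fundamental groups. So a characterization of completable $5$-manifolds cannot be phrased in those terms, nor in terms of $M\times[0,1]$.
\item The central question left open in \cite{GG20} is whether Conditions (a), (c) and (d) guarantee a $\mathcal Z$-compactification. This paper does not answer it. We prove only that $W$ has no $\mathcal Z$-compactification whose boundary is a finite-dimensional ANR.
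\end{enumerate}
\end{remark}

\subsection{The Ribbon Completion Theorem}

By a \emph{$4$-pair} we mean a finite oriented Poincar\'e pair $(X,S)$ of formal dimension $4$ in which $X$ is connected and $S$ is a closed $3$-manifold, either connected or empty. A \emph{manifold model} for $(X,S)$ is a compact topological $4$-manifold $Y$ with $\partial Y=S$, together with a homotopy equivalence $Y\to X$ that is the identity on $S$.

\begin{definition}
A \emph{band} over a $4$-pair $(X,S)$ is a compact smooth $5$-manifold $E$ with $\partial E=S\times S^1$, together with a simple homotopy equivalence $h:E\to X\times S^1$ that is the identity on $S\times S^1$. The infinite cyclic cover of $E$ pulled back from $X\times\R$ is a \emph{ribbon} over $(X,S)$.
\end{definition}

\begin{theorem}[Ribbon Completion Theorem]\label{ribbon}
Let $(X,S)$ be a $4$-pair with $\pi=\pi_1(X)$. Suppose it is the target of a degree one normal map from a smooth manifold, equal to the identity on $S$, whose obstruction in $L^h_4(\Z\pi)$ vanishes. Then there is a ribbon $U$ over $(X,S)$, and every such ribbon has the following properties.
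\begin{enumerate}
\item $U$ satisfies Conditions (a)--(d).
\item If $U$ is completable, then $(X,S)$ has a manifold model.
\item The converse of (2) holds when $X$ is aspherical and $\pi$ is a CAT(0) group.
\end{enumerate}
\end{theorem}

In part (2) no assumption is made on how the completion treats the product structure on $\partial U=S\times\R$. In particular, the added compactum may be wild.

The deep ingredient in Theorem \ref{main} is the existence of $4$-pairs without manifold models. That result is due to OpenAI \cite{OA1,OA2}, and we quote it without proof. What we supply is the comparatively short passage from those $4$-pairs to noncompact $5$-manifolds.

\subsection{Outline of this paper}

Earlier work is reviewed in \S\ref{earlier}, and terminology is fixed in \S\ref{conv}. In \S\ref{input} we state the $4$-dimensional input. In \S\ref{cond} we construct ribbons and check the four conditions. The proof of Theorem \ref{ribbon} is finished in \S\ref{nec} and \S\ref{suff}, and Theorem \ref{main} is proved in \S\ref{proofmain}. In \S\ref{zcomp} we turn to $\mathcal Z$-compactifications.

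\section{Manifold completions in dimensions 4 and 5}\label{earlier}

Counterexamples to Siebenmann's theorem in dimension $4$ were found by Weinberger \cite{Wei87} and by Kwasik and Schultz \cite{KS88}. In dimension $5$, the smooth and PL versions fail for reasons coming from Rochlin's and Donaldson's theorems, but those reasons do not obstruct a topological boundary.

Quinn \cite{Qui82} and Freedman and Quinn \cite[\S11.9]{FQ90} proved the topological version for ends with good fundamental group. The analogous statement for noncompact boundary appears in \cite[\S2]{GG20}. These proofs use the disk embedding theorem in a $4$-dimensional cross-section of the end. The failure of disk embedding for free groups \cite{OA1} therefore invalidates the proofs for general groups. Theorem \ref{main} shows that it also invalidates the conclusions.

Our method belongs to a familiar circle of ideas. Multiplying a surgery problem by a circle to reach dimension $5$ goes back to Shaneson \cite{Sha69}. Weinberger \cite{Wei87} used low-dimensional surgery in this way to study fibering and end problems, and his paper is the closest predecessor of this one. The words ``band'' and ``ribbon'' are adapted from Hughes and Ranicki \cite{HR96}. The criterion in Theorem \ref{ribbon}(3) should be compared with the relative realization problem for aspherical pairs studied by Davis and Hillman \cite{DH26}.

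\section{Conventions, notation, and terminology}\label{conv}

We follow \cite{GG20}. A codimension $0$ submanifold $N\subseteq M$ is \emph{clean} if it is closed and its frontier is a properly embedded locally flat submanifold. We write $\partial_MN=N\cap\partial M$. A \emph{$0$-neighborhood of infinity} is a clean neighborhood of infinity whose components are noncompact and have connected frontiers.

Condition (b) asks for arbitrarily small $0$-neighborhoods of infinity each of whose components $N$ has the following property. For some cofinal sequence $\{V_j\}$ of clean neighborhoods of infinity in $N$, the sets $\partial_MN\cup V_j$ are connected and the inverse sequence $\{\pi_1(\partial_MN\cup V_j)\}$ is stable.

Conditions (a), (c) and (d) are those of Chapman and Siebenmann \cite{CS76}. If $I^\infty$ denotes the Hilbert cube, then $M$ satisfies these three conditions if and only if $M\times I^\infty$ is $\mathcal Z$-compactifiable.

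Two nested sequences of sets are \emph{interleaved} if each term of either sequence contains a term of the other. Interleaved sequences are isomorphic in the pro-homotopy category, through inclusions.

Given a band $(E,h)$, we may assume that the circle coordinate of $h$ is smooth. The lift of $h$ to the ribbon is written
\[
\bar h=(q,\rho):U\longrightarrow X\times\R .
\]
It is the identity on $\partial U=S\times\R$, and $\rho$ is proper.

\section{Poincar\'e pairs without manifold models}\label{input}

The first part of the next theorem is \cite[Proposition 2.1]{OA2} together with the corollary on $\pi_1(S)$ in \S2 of that paper. The second part is \cite[Theorem 1.1]{OA2} together with the construction in its \S3. Both depend on the obstruction developed in \cite{OA1}.

\begin{theorem}[OpenAI]\label{oa}\
\begin{enumerate}
\item There are a compact oriented smooth $4$-manifold $D$ with connected boundary $S$, a finitely generated free group $H$ with classifying graph $BH$, and a map $c:D\to BH$ inducing an isomorphism on $\pi_1$, with these properties.
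\begin{enumerate}[(i)]
\item The module $\pi_2(D)$ has a hyperbolic $\Z H$-basis represented by framed immersed spheres.
\item Attaching a $3$-cell along each basis sphere gives an oriented Poincar\'e pair $(P,S)$ with $P\simeq BH$.
\item The homomorphism $\pi_1(S)\to H$ is onto.
\item No compact oriented topological $4$-manifold with boundary $S$ has a homotopy equivalence to $BH$ whose restriction to $S$ is homotopic to $c|_S$.
\end{enumerate}
\item Davis's reflection trick assembles finitely many copies of $P$ into an oriented aspherical $4$-dimensional Poincar\'e complex $Q$, and the corresponding copies of $D$ into a closed $4$-manifold. The group $\pi_1(Q)$ is not the fundamental group of any closed aspherical topological $4$-manifold.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{normal}
The $4$-pairs $(P,S)$ and $(Q,\varnothing)$ satisfy the hypothesis of Theorem \ref{ribbon}, and neither has a manifold model.
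\end{lemma}

\begin{proof}
A manifold model is orientable, since it is homotopy equivalent as a pair to an oriented Poincar\'e pair. So the last assertion follows from Theorem \ref{oa}.

Let $X$ be $P$ or $Q$. In each case $X$ is obtained from an oriented PL, hence smoothable, $4$-manifold $Y$ by attaching $3$-cells along framed immersed spheres. Spheres in different copies of $D$ are disjoint, so the intersection matrix over $\Z\pi$ is hyperbolic. The inclusion $f:Y\to X$ is $2$-connected and has degree one. The stable normal bundle of $Y$ is trivial on each framed sphere, so it extends over $X$. This makes $f$ a normal map.

The spheres generate the surgery kernel. They are independent because their intersection matrix is invertible. Since the orientation character is trivial, the map
\[
\Z\pi/\{a-\bar a\}\longrightarrow\Z\pi,\qquad a\mapsto a+\bar a,
\]
is injective, so the intersection form determines its quadratic refinement. The kernel is therefore a hyperbolic quadratic form, and the surgery obstruction vanishes.
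\end{proof}

\section{Ribbons and the four conditions}\label{cond}

\begin{lemma}\label{exist}
Under the hypothesis of Theorem \ref{ribbon}, there is a band over $(X,S)$. If $X=P$, the band is stably parallelizable.
\end{lemma}

\begin{proof}
Let $f$ be the given normal map. The obstruction of $f\times\operatorname{id}_{S^1}$ in $L_5^s(\Z[\pi\times\Z])$ is the image of the obstruction of $f$ under the product homomorphism from $L_4^h(\Z\pi)$ \cite{Sha69}. It is therefore zero. Smooth surgery is available in dimension $5$ for all finitely presented groups \cite{Wal70}. So $f\times\operatorname{id}_{S^1}$ is normally bordant, rel boundary, to a simple homotopy equivalence $h:E\to X\times S^1$.

The stable normal bundle of $E$ is pulled back from an oriented bundle over $X$. When $X=P$ that bundle is trivial, because $P$ has the homotopy type of a graph.
\end{proof}

The next lemma will be used in each of the remaining computations at infinity.

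\begin{lemma}\label{tower}
Let $U$ be a ribbon over $(X,S)$ and let $T\subseteq\R$ be closed. Suppose that either $J_j=[j,\infty)$ for all $j$, or $J_j=\{t:|t|\geq j\}$ for all $j$. Then $\bar h$ induces an isomorphism of pro-homotopy types
\[
\bigl\{(S\times T)\cup\rho^{-1}(J_j)\bigr\}_j\longrightarrow\bigl\{(S\times T)\cup(X\times J_j)\bigr\}_j ,
\]
and the inverse maps and homotopies can be taken to fix $S\times T$.
\end{lemma}

\begin{proof}
The homotopy equivalence $h$ is the identity on $S\times S^1$, and both inclusions of $S\times S^1$ are cofibrations. So $h$ is a homotopy equivalence rel $S\times S^1$.

Lift an inverse and the two homotopies to the infinite cyclic covers. This gives a map $g:X\times\R\to U$ and homotopies $g\bar h\simeq\operatorname{id}$ and $\bar hg\simeq\operatorname{id}$, all fixing $S\times\R$. By compactness of $E$ and $X\times S^1$, there is an integer $b$ such that none of them changes the real coordinate by more than $b$.

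Thus $g$ carries term $j+b$ of the second sequence into term $j$ of the first. The two homotopies move term $j+b$ of each sequence within term $j$ of the same sequence.
\end{proof}

In particular $U$ has two ends, on which $\rho$ tends to $+\infty$ and $-\infty$. For integers $j\geq t$ put
\[
A_j(t)=\bigl(S\times[t,\infty)\bigr)\cup\rho^{-1}[j,\infty).
\]
The space $(S\times[t,\infty))\cup(X\times[j,\infty))$ deformation retracts onto $X\times\{j\}$. So Lemma \ref{tower} shows that
\begin{equation}\label{key}
q:\{A_j(t)\}_j\longrightarrow X\quad\text{is an isomorphism of pro-homotopy types.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{ribbon}(1)]
By West's theorem \cite{Wes70}, the simple homotopy equivalence $h$, multiplied by the identity of $I^\infty$, is homotopic to a homeomorphism $E\times I^\infty\to X\times S^1\times I^\infty$. That homeomorphism lifts to
\[
U\times I^\infty\approx X\times\R\times I^\infty .
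\]
The right side has the $\mathcal Z$-compactification $X\times[-\infty,\infty]\times I^\infty$. So Conditions (a), (c) and (d) hold.

If $S=\varnothing$, Condition (b) is ordinary $\pi_1$-stability of the two ends. That is a proper homotopy invariant, and it holds for $X\times\R$.

Now assume $S\neq\varnothing$. By symmetry we need only treat the positive end. Let $t$ be a large regular value of $\rho$, and let $N$ be the unbounded component of $\rho^{-1}[t,\infty)$. Then $\partial_UN=S\times[t,\infty)$. Make the frontier of $N$ connected by removing neighborhoods of arcs in $\inte U$. This does not change $\partial_UN$.

Let $\{V_j\}$ be a cofinal sequence of clean connected neighborhoods of the end in $N$. Each $V_j$ contains a tail of $S\times[t,\infty)$, so $\partial_UN\cup V_j$ is connected. The sequence $\{\partial_UN\cup V_j\}$ is interleaved with $\{A_j(t)\}$. Choose the base point in $S\times[t,\infty)$, where it is fixed by the maps and homotopies of Lemma \ref{tower}. Then $\{\pi_1(\partial_UN\cup V_j)\}$ is pro-isomorphic to the constant sequence $\pi$. Since $t$ can be arbitrarily large, Condition (b) holds.
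\end{proof}

\section{Proof of the Ribbon Completion Theorem: necessity}\label{nec}

We will find a manifold model inside the boundary of an arbitrary completion. With Theorem \ref{main}(2) in mind, we allow the ribbon to be modified on a compact set.

\begin{proposition}\label{model}
Let $U$ be a ribbon over $(X,S)$. Let $M$ be obtained from $U$ by attaching finitely many handles, possibly none, along $S\times(-2,-1)$. If $M$ is completable, then $(X,S)$ has a manifold model.
\end{proposition}

\begin{proof}
Extend $\rho$ continuously over the handles with negative values. Write $M=\widehat M\setminus C$, where $\widehat M$ is a completion. Then $\partial M=\partial\widehat M\setminus C$.

Each $z\in C$ has a half-ball neighborhood $O$ in $\widehat M$ that misses the compact set $\rho^{-1}[-j,j]$, for any prescribed $j$. The set $O\setminus C$ is connected, since it contains $\inte O$ as a dense subset. So $\rho$ tends either to $+\infty$ or to $-\infty$ at $z$. This splits $C$ into disjoint compact sets $C_+$ and $C_-$. The sets $C_+\cup\rho^{-1}[j,\infty)$ are compact neighborhoods of $C_+$, and their intersection is $C_+$.

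Let
\[
Y=\bigl(S\times[0,\infty)\bigr)\cup C_+\subseteq\partial\widehat M .
\]
Then $Y$ is compact, and $Y\setminus(S\times\{0\})$ is open in $\partial\widehat M$. So $Y$ is a compact $4$-manifold with boundary $S\times\{0\}=S$.

\medskip
\noindent\textsc{Claim.} \emph{There is a homotopy equivalence $Y\to X$ that is the identity on $S$.}
\medskip

Choose a collar $\kappa:\partial\widehat M\times[0,1]\to\widehat M$ with $\kappa(y,0)=y$, and choose a metric $d$ on $\partial\widehat M$. For $y\in Y$ put
\[
\lambda_j(y)=\max\{0,\;1/j-d(y,C_+)\},
\]
and let
\[
B_j=\{\kappa(y,s)\mid y\in Y,\ 0\leq s\leq\lambda_j(y)\}\setminus C_+ .
\]
We consider only those $j$ so large that $\lambda_j$ vanishes near $S$ and $B_j\subseteq\rho^{-1}[0,\infty)$.

The function $\lambda_j$ is positive on $C_+$. So increasing the coordinate $s$ defines a deformation retraction of $B_j$ onto the graph of $\lambda_j$. Hence the projection $B_j\to Y$, $\kappa(y,s)\mapsto y$, is a homotopy equivalence. These projections commute with the inclusions $B_{j+1}\hookrightarrow B_j$, so the inclusions are homotopy equivalences as well.

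On the other hand, $B_j\cup C_+$ is the union of $Y$ with the set of points $\kappa(y,s)$ satisfying $d(y,C_+)+s\leq1/j$. The latter sets form a neighborhood basis for $C_+$ in $\widehat M$. It follows that $\{B_j\}$ is interleaved with $\{A_j(0)\}$.

By (\ref{key}), $q:\{B_j\}\to X$ is an isomorphism of pro-homotopy types. Since the bonding maps are homotopy equivalences, $q:B_j\to X$ is a homotopy equivalence. So is the map
\[
Y\longrightarrow X,\qquad y\mapsto q\bigl(\kappa(y,\lambda_j(y))\bigr).
\]
On $S$ we have $\lambda_j=0$ and $q=\operatorname{id}$. This proves the claim and the proposition.
\end{proof}

Theorem \ref{ribbon}(2) is the case in which no handles are attached.

\section{Proof of the Ribbon Completion Theorem: sufficiency}\label{suff}

Bartels and L\"uck \cite{BL12} proved that, for a torsion-free CAT(0) group, the Whitehead and lower $K$-groups vanish and the $L$-theory assembly map is an isomorphism. We use the standard consequence obtained from the surgery exact sequence rel boundary. Consider a homotopy equivalence between compact orientable aspherical manifolds of dimension at least $5$ with such a fundamental group. If it is a homeomorphism on the boundary, then it is homotopic rel boundary to a homeomorphism.

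\begin{proof}[Proof of Theorem \ref{ribbon}(3)]
Let $Y$ be a manifold model for $(X,S)$. The map $Y\to X$ has a homotopy inverse rel $S$. Composing $h$ with that inverse gives a homotopy equivalence $E\to Y\times S^1$ that is the identity on the boundary.

The group $\pi\times\Z$ is CAT(0), and it is torsion-free because $X$ is finite and aspherical. So this equivalence is homotopic to a homeomorphism. Passing to infinite cyclic covers gives $U\approx Y\times\R$, and $Y\times[-\infty,\infty]$ is a completion.
\end{proof}

\section{Proof of the Noncompletion Theorem}\label{proofmain}

Using Lemmas \ref{normal} and \ref{exist}, choose a band $E_Q$ over $(Q,\varnothing)$ and a stably parallelizable band $E$ over $(P,S)$. Let $W$ and $U$ be their ribbons. By Theorem \ref{ribbon} and Lemma \ref{normal}, both satisfy Conditions (a)--(d) and neither is completable. Let $r$ be the rank of $H$.

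\begin{proof}[Proof of Theorem \ref{main}(1)]
The manifold $E_Q$ is closed, and its infinite cyclic cover $W$ is homotopy equivalent to the aspherical complex $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Since $\pi_1(S)\to H$ is onto, there are disjoint smoothly embedded circles $\gamma_1,\dots,\gamma_r$ in $S\times(-2,-1)$ that represent a free basis of $H$. Attach a $2$-handle to $U$ along each of them, and call the result $M$. Then $M$ is contractible, because $U\simeq BH$.

Conditions (a)--(d) depend only on a neighborhood of infinity, so $M$ satisfies them. By Proposition \ref{model}, $M$ is not completable.

It remains to identify $\inte M$. By Stallings's theorem \cite{Sta62}, it is enough to show that $\inte M$ is simply connected at infinity. Put
\[
F_j=\{x\in U:|\rho(x)|\geq j\},\qquad j\geq3 .
\]
By \cite[Lemma 4.2]{GG20}, the fundamental group at infinity of $\inte M$ is represented by $\{\pi_1(\partial M\cup F_j)\}$.

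Viewed from $\partial M$, each $2$-handle is a thickened $3$-cell. So adding the handles to $\partial M\cup F_j$ does not change its fundamental group. The resulting space is $\partial U\cup F_j$ with thickened $2$-cells attached along the $\gamma_i$. Therefore
\[
\pi_1(\partial M\cup F_j)\cong\pi_1(\partial U\cup F_j)\big/\langle\!\langle\gamma_1,\dots,\gamma_r\rangle\!\rangle .
\]

Apply Lemma \ref{tower} with $T=\R$. It shows that $\{\pi_1(\partial U\cup F_j)\}$ is pro-isomorphic to
\[
\pi_1(P\cup_SP)=H*_{\pi_1(S)}H\cong H .
\]
The last isomorphism holds because both maps from $\pi_1(S)$ are the same surjection. The pro-isomorphism fixes the classes of the $\gamma_i$, and those classes normally generate $H$. So the quotient sequence is pro-trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $K=BH\times S^1$ and $E_0=\bigl(\natural_r\,S^1\times D^3\bigr)\times S^1$. The finite $2$-complex $K$ is homotopy equivalent to both $E$ and $E_0$. The equivalences are simple, since $\Wh(H\times\Z)=0$.

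For each of these two manifolds, the fundamental group of the boundary surjects onto $H\times\Z$. So the double has fundamental group $H\times\Z$. The double is the boundary of the product with $[0,1]$. Thus $E\times[0,1]$ and $E_0\times[0,1]$ are $6$-dimensional thickenings of $K$ in the sense of Wall \cite{Wal66}.

Thickenings of a $k$-complex in dimension $n\geq\max\{6,2k+1\}$ are classified by their stable tangent bundles \cite[\S5]{Wal66}. Both of these thickenings are stably parallelizable. So there is a homeomorphism $E\times[0,1]\approx E_0\times[0,1]$ compatible with the maps from $K$. It lifts to a homeomorphism $U\times[0,1]\approx U_0\times[0,1]$.
\end{proof}

\begin{corollary}\label{fiber}
The closed aspherical $5$-manifold $E_Q$ is simple homotopy equivalent to $Q\times S^1$, but the resulting map $E_Q\to S^1$ is not homotopic to the projection of a topological fiber bundle.
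\end{corollary}

\begin{proof}
If it were, the fiber $F$ would be a compact space with $F\times\R\approx W$. So $F$ would be an ANR homology $4$-manifold homotopy equivalent to $Q$, and $F\times\R$ would be a manifold. By Quinn's resolution theorem, stated in the next section, there would be a closed topological $4$-manifold homotopy equivalent to $Q$. This contradicts Theorem \ref{oa}.
\end{proof}

\section{$\mathcal Z$-compactifications of the examples}\label{zcomp}

The Stable $\mathcal Z$-compactification Theorem of \cite{GG20} applies in dimension $5$, so $W\times[0,1]$ is completable. One might hope to compactify $W$ itself by allowing a boundary that is only a generalized manifold. That is not possible.

We use the following facts from Quinn's work \cite{Qui87}. A connected finite-dimensional ANR homology manifold has an integer-valued index. The index is unchanged on passing to a connected open subset or multiplying by $\R$, and it equals $1$ for manifolds. A closed homology manifold of dimension at least $4$ with index $1$ is the cell-like image of a topological manifold, and so is homotopy equivalent to one.

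\begin{proposition}
The manifold $W$ has no $\mathcal Z$-compactification whose $\mathcal Z$-boundary is a finite-dimensional ANR.
\end{proposition}

\begin{proof}
Suppose $\widehat W=W\sqcup Z$ is such a compactification, and let $Z_+$ be the component of $Z$ at the positive end. A $\mathcal Z$-boundary has the shape of the end it compactifies \cite[Theorem 8.4]{Gui16}. So (\ref{key}) shows that the compact ANR $Z_+$ is homotopy equivalent to $Q$.

The local homology of $\widehat W$ vanishes at the points of $Z$. Hence $\widehat W$ is an ANR homology $5$-manifold with boundary $Z$, and $Z$ is a homology $4$-manifold; see \cite{Mit90} and \cite{AG99}. Attaching an exterior collar $Z\times[0,\infty)$ gives a connected ANR homology $5$-manifold without boundary.

This space contains the manifold $W$ as an open subset, so its index is $1$. It also contains $Z_+\times(0,\infty)$ as an open subset, so $Z_+$ has index $1$. Then $Q$ is homotopy equivalent to a closed topological $4$-manifold, contrary to Theorem \ref{oa}.
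\end{proof}

This argument says nothing about $\mathcal Z$-boundaries that fail to be locally simply connected.

\medskip
\noindent\textbf{Question.} \emph{Does $W$ admit a $\mathcal Z$-compactification?}
\medskip

A negative answer would give a counterexample to the question of \cite{GG20} that has stable fundamental group at infinity. Such an example cannot exist in dimensions $\geq6$. A positive answer would realize the shape of $Q$ by a homology $4$-manifold, although no topological manifold realizes it.

\begin{thebibliography}{OA26b}

\bibitem[AG99]{AG99} F. D. Ancel and C. R. Guilbault, \emph{$\mathcal Z$-compactifications of open manifolds}, Topology 38 (1999), 1265--1280.

\bibitem[BL12]{BL12} A. Bartels and W. L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012), 631--689.

\bibitem[CS76]{CS76} T. A. Chapman and L. C. Siebenmann, \emph{Finding a boundary for a Hilbert cube manifold}, Acta Math. 137 (1976), 171--208.

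\bibitem[DH26]{DH26} J. F. Davis and J. A. Hillman, \emph{Aspherical $PD_4$-pairs}, arXiv:2608.21717.

\bibitem[FQ90]{FQ90} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GG20]{GG20} S. Gu and C. R. Guilbault, \emph{Compactifications of manifolds with boundary}, J. Topol. Anal. 12 (2020); arXiv:1712.05995.

\bibitem[Gui16]{Gui16} C. R. Guilbault, \emph{Ends, shapes, and boundaries in manifold topology and geometric group theory}, in Topology and Geometric Group Theory, Springer, 2016; arXiv:1210.6741.

\bibitem[HR96]{HR96} B. Hughes and A. Ranicki, \emph{Ends of complexes}, Cambridge University Press, 1996.

\bibitem[KS88]{KS88} S. Kwasik and R. Schultz, \emph{Desuspension of group actions and the ribbon theorem}, Topology 27 (1988), 443--457.

\bibitem[Mit90]{Mit90} W. J. R. Mitchell, \emph{Defining the boundary of a homology manifold}, Proc. Amer. Math. Soc. 110 (1990), 509--513.

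\bibitem[Obr83]{Obr83} G. O'Brien, \emph{The missing boundary problem for smooth manifolds of dimension greater than or equal to six}, Topology Appl. 16 (1983), 303--324.

\bibitem[OA26a]{OA1} OpenAI, \emph{A marked tensor obstruction to four-dimensional disk embedding}, preprint, 2026, github.com/openai/math.

\bibitem[OA26b]{OA2} OpenAI, \emph{A PD4 group without an aspherical manifold model}, preprint, September 24, 2026, github.com/openai/math.

\bibitem[Qui82]{Qui82} F. Quinn, \emph{Ends of maps. III. Dimensions 4 and 5}, J. Differential Geom. 17 (1982), 503--521.

\bibitem[Qui87]{Qui87} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987), 285--291.

\bibitem[Sha69]{Sha69} J. L. Shaneson, \emph{Wall's surgery obstruction groups for $G\times\Z$}, Ann. of Math. 90 (1969), 296--334.

\bibitem[Sie65]{Sie65} L. C. Siebenmann, \emph{The obstruction to finding a boundary for an open manifold of dimension greater than five}, Ph.D. thesis, Princeton University, 1965.

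\bibitem[Sta62]{Sta62} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962), 481--488.

\bibitem[Wal66]{Wal66} C. T. C. Wall, \emph{Classification problems in differential topology. IV. Thickenings}, Topology 5 (1966), 73--94.

\bibitem[Wal70]{Wal70} C. T. C. Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.

\bibitem[Wei87]{Wei87} S. Weinberger, \emph{On fibering four- and five-manifolds}, Israel J. Math. 59 (1987), 1--7.

\bibitem[Wes70]{Wes70} J. E. West, \emph{Mapping cylinders of Hilbert cube factors}, General Topology Appl. 1 (1971), 111--125.

\end{thebibliography}
\end{document}
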